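\documentclass[12pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\LIM}{\operatorname{LIM}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
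\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newenvironment{psmallmatrix}
{\left(\begin{smallmatrix}}
{\end{smallmatrix}\right)}

\begin{document}
\title{A converse theorem for GL(3) without Euler products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Weil's converse theorem to degree three. Suppose that the
coefficients of a Dirichlet series are bounded in mean square, and that
its twists by primitive Dirichlet characters satisfy functional equations
with the conductors and root numbers expected in degree three. We show
that the series is a finite combination, with Dirichlet polynomials as
coefficients, of cuspidal $L$-functions on $\mathrm{GL}(3)$. No Euler
product or Hecke relation is assumed, and the gamma factors are not
prescribed. This settles the cuspidal case of a problem of Booker.
\end{abstract}

\maketitle

\section{Introduction}

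Weil's converse theorem \cite{W} recognizes a modular form from the
functional equations of the primitive character twists of one Dirichlet
series, and it needs no Euler product. The converse theorem for $\GL_3$ of
Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} does need one, and so do
the later proofs in \cite{MS,G,BL}. In this paper we remove that
hypothesis. We also allow arbitrary gamma factors of Selberg's type, and
we deduce their shape from the functional equations.

Fix an integer $N\ge1$ and two finite products
\[
\gamma_\pm(s)=C_\pm^{s}\prod_j\Gamma(\lambda_{\pm,j}s+\mu_{\pm,j}),
\qquad C_\pm,\lambda_{\pm,j}>0,\quad
\Re\mu_{\pm,j}>-\tfrac12\lambda_{\pm,j}.
\]
We write $\tau(\chi)$ for the Gauss sum, $L(s,\pi)$ for the finite part of
an automorphic $L$-function, and $\overline f(s)=\overline{f(\bar s)}$.

\begin{theorem}\label{mainthm}
Let $F(s)=\sum_{n\ge1}a_nn^{-s}$ be a Dirichlet series with
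\begin{equation}\label{meansq}
\sum_{n\le X}|a_n|^2\ll X.
\end{equation}
For a primitive character $\chi$ of conductor $q$ with $\chi(-1)=\pm1$, put
\[
\Lambda(s,\chi)=q^{3s/2}\gamma_\pm(s)\sum_{n\ge1}a_n\chi(n)n^{-s}.
\]
Assume that, for all but finitely many primitive $\chi$ with $q$ congruent
to $1$ or $-1$ modulo $N$, the function $\Lambda(s,\chi)$ is entire of finite
order and
\begin{equation}\label{funceq}
\Lambda(s,\chi)=\epsilon\,\chi(N)\frac{\tau(\chi)^3}{q^{3/2}}\,
\overline{\Lambda(1-\bar s,\chi)},
\end{equation}
where $|\epsilon|=1$ and $\epsilon$ depends only on $\chi(-1)$ and
$q\bmod N$. Then
\[
F(s)=\sum_\pi P_\pi(s)L(s,\pi),\qquad
P_\pi(s)=\sum_{r\mid N/N_\pi}c_{\pi,r}\,r^{-s}.
\]
Here $\pi$ runs over finitely many cuspidal automorphic representations of
$\GL_3(\A_\Q)$, each with central character of finite order and conductor
$N_\pi$ dividing $N$. If $P_\pi\ne0$, then $\gamma_+(s)$ and $\gamma_-(s)$
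are constant multiples of $N^{s/2}L(s,\pi_\infty)$ and
$N^{s/2}L(s,\pi_\infty\otimes\sgn)$.
\end{theorem}

\begin{corollary}\label{cor}
Assume in addition that
$F(s)=\exp\bigl(\sum_{n\ge2}\frac{f(n)}{\log n}n^{1/2-s}\bigr)$, where
$f(n)\ll_k(\log n)^{-k}$ for every $k$. Then $F(s)=L(s,\pi)$ for a single
cuspidal representation $\pi$ of conductor $N$. In particular, $F$ has an
Euler product.
\end{corollary}

\begin{remarks}\hspace{1pt}
\begin{enumerate}
\item
Conversely, every cuspidal $\pi$ with central character of finite order
satisfies the hypotheses with $N=N_\pi$. The estimate \eqref{meansq} is
then the Rankin--Selberg bound.

\item
In \cite[\S1.3]{B1}, Booker posed two problems about the hypotheses of
converse theorems. The first was to do without root numbers for $\GL_2$.
He solved it in \cite{B2}, and Agarwal and Krishnamurthy \cite{AK} gave a
version over global fields. The second was to do without the Euler product
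for $\GL_3$, assuming his axiom (A1). That axiom contains the extra
hypothesis of Corollary~\ref{cor}, so the corollary solves the second
problem for series satisfying \eqref{meansq}.

\item
Weil's theorem does not extend to higher degree for formal reasons. As
recalled in \cite{B1}, certain Shintani zeta functions satisfy twisted
functional equations but do not come from automorphic representations.
Unspecified gamma factors were treated in degree two by Booker, Farmer and
Lee \cite{BFL}. For the opposite problem, with an Euler product and no
twists, see \cite{BLZ}.

\item
We do not treat Eisenstein series, which violate \eqref{meansq}. We also
keep the factor $\tau(\chi)^3$ in \eqref{funceq}, so the question raised
in \cite{AK} about arbitrary root numbers for $\GL_3$ is not answered here.
\end{enumerate}
\end{remarks}

We take from \cite{JPSS} and from Miller and Schmid \cite{MS} the
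comparison of two Whittaker sums on the Heisenberg group. The idea of
detecting automorphy by correlations at large scales is due to Venkatesh
\cite{V}. Blomer and Leung \cite{BL} carried it out for $\GL_3$, assuming
the Hecke relations and the Ramanujan bound. Our argument uses no trace
formula, and runs as follows.

A form on $\GL_3$ has coefficients $A(m,n)$, whereas $F$ and its conjugate
supply only $A(1,n)$ and $A(m,1)$. An Euler product would provide the
remaining coefficients, together with identities for the imprimitive
characters (see \cite{KZ}). Without it we can form only two incomplete
Whittaker sums $\phi$ and $\phi'$, one for each maximal parabolic subgroup.
The functional equations then say that
\[
\Pi\phi=\Pi\phi',
\]
where $\Pi=\prod_p\Pi_p$ is an orthogonal projection which removes the
imprimitive characters.

We do not try to fill in the missing coefficients directly. Instead we push
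$\Pi\phi$ along expanding parabolic orbits and take a weak limit $J$ in
$L^2(\SL_3(\Q)\backslash\SL_3(\A_\Q))$. The large sieve shows that the two
parabolic subgroups give the same limit. This forces $J$ to be cuspidal,
whatever the gamma factors are. A local argument at each large prime then
gives $J=\Pi\Phi$, with $\Phi$ of bounded level.

The main step is to show that $J=0$ implies $F=0$. A count of pairs of
lattice vectors proves that $\phi$ is then small away from the cusp. The
functional equations relate scale $X$ to scale nearly $X^2$, and they
barely move points in the space of lattices. Each use of them therefore
doubles the exponent of the height up to which $\phi$ is small. After
boundedly many steps the coefficients of $F$ are seen to decay, and this
forces them to vanish. A dimension count finishes the proof.

\section{Preliminaries}

Write $e(x)=e^{2\pi ix}$. Put $G=\SL_3(\R)$, which we identify with
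$\mathrm{PGL}_3(\R)$. Let $U$ be the group of matrices $u(x_1,x_2,x_3)$,
and define an automorphism $\iota$ of $\SL_3$, by
\[
u(x_1,x_2,x_3)=\begin{psmallmatrix}1&x_1&x_3\\&1&x_2\\&&1\end{psmallmatrix},
\qquad
\iota(g)=w_0\,{}^tg^{-1}w_0^{-1},\qquad
w_0=\begin{psmallmatrix}&&-1\\&1&\\1&&\end{psmallmatrix}.
\]
Then $\iota(u(x_1,x_2,x_3))=u(x_2,-x_1,x_3-x_1x_2)$. Let $V\subset U$ be the
subgroup $x_1=0$. Embed $\SL_2$ in the upper left corner and put
$P=\SL_2\ltimes V$. The group $P'=\iota(P)=\iota^{-1}(P)$ is the stabilizer
of the column vector $e_1$.

Let $P^*\subset G$ be the image of the matrices
$\begin{psmallmatrix}A&*\\0&1\end{psmallmatrix}$ with $A\in\GL_2(\R)$. Let
$P^+$ be the subgroup $\det A>0$, and let $P_X$ be the coset $\det A=1/X$
of $P(\R)$. To $t=t(y,y')=\diag(yy',y',1)$ we always attach
\[
X=\frac1{yy'^2},\qquad Y=\frac1{y^2y'},\qquad Q=\frac1{yy'}.
\]
Thus $t\in P_X$, $\iota(t)=t(y',y)\in P_Y$, $XY=Q^3$ and $y=X/Q^2$.

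Let $H$ be one of $U,P,P',\SL_3$, and let $H(L)$ be its intersection with
the principal congruence subgroup $\Gamma(L)$. A function on a coset
$H(\R)g$ has \emph{level} $L$ if it is left $H(L)$-invariant. By strong
approximation, $H(\A_f)$ acts on functions of finite level: $x$ sends
$\Theta$ to $\Theta(\sigma^{-1}\cdot)$, where $\sigma\in H(\Q)$ is close to
$x$. This action commutes with right translations. It is unitary for the
invariant probability measure on $H(L)\backslash H(\R)g$.

We denote the resulting $L^2$-norms on $U(\R)t$, $P_X$ and $G$ by
$\|\cdot\|_t$, $\|\cdot\|_X$ and $\|\cdot\|$, and label inner products in
the same way. The completion for $G$ is
$\cL=L^2(\SL_3(\Q)\backslash\SL_3(\A_\Q))$. A \emph{test function} is a
smooth function on $G$ of some level $L$, compactly supported modulo
$\Gamma(L)$. Expanding horospheres equidistribute, by mixing (cf.\
\cite{EM}). Hence, for $\Psi$ bounded, continuous and of finite level,
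\begin{equation}\label{equi}
\|\Psi\|_X\longrightarrow\|\Psi\|\qquad(X\to\infty).
\end{equation}

Let $|g|$ be the larger of the operator norms of $g^{\pm1}\in\SL_3(\R)$.
We use two heights, the second defined on $P^+$:
\[
\hgt(g)=\min_{\gamma\in\SL_3(\Z)}|\gamma g|,\qquad
\hgt_2\begin{psmallmatrix}A&*\\0&1\end{psmallmatrix}
=\max_{0\ne z\in\Z^2}\frac{\det A}{|zA|^2}.
\]
The first is $\iota$-invariant. Both change by a factor at most
$\ell^{O(1)}$ under left translation by an element of $P(\Q)$ with
denominator $\ell$. They change by a factor at most $|x|^{O(1)}$ under
right translation by $x$. In $P_X$, the set $\hgt_2>H$ has measure
$O(1/H)$, and $\hgt\ll(XH)^{O(1)}$ on its complement. On $U(\R)t$ we have
$\hgt_2\le\max(y,1/y)$.

\subsection{Tame and small quantities}
Let $X\to\infty$ along an arbitrary sequence. A quantity is \emph{tame} if
it is at most $X^{o(1)}$, and \emph{small} if it is $O(X^{-\delta})$ for
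some $\delta>0$. A smooth function depending on $X$ is tame if its level,
the size of its support, and the supremum of each fixed derivative are
tame. For a test function, the support is measured by $\hgt$.

The letter $\Delta\ge2$ denotes a tame parameter at our disposal. The letter
$B$ denotes a tame quantity \emph{independent of $\Delta$}, and $c,C$ are
positive constants. We repeatedly use the following principle:
\begin{equation}\label{principle}
\begin{gathered}
\text{if $|Z|\le B\Delta^{-c}+\text{small}$ for every tame $\Delta$,}\\
\text{along every subsequence, then $Z$ is small.}
\end{gathered}
\end{equation}
Indeed, otherwise $|Z|\ge X^{-o(1)}$ along a subsequence, and
$\Delta=2+(2B/|Z|)^{1/c}$ gives a contradiction.

A quantity which is small for all tame data is uniformly small in any
uniformly tame family, as one sees by taking the worst member for each $X$.
Sums over $d\le\Delta$ are always treated term by term. Each term will have
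tame level, although the sum need not.

\subsection{Whittaker sums}
Fix a multiple $M$ of $N$ divisible by all primes up to the absolute
constant $p_0\ge3$ of Lemma~\ref{lemma-glue}. From now on a \emph{sequence}
is a family $(a_n)$ indexed by the nonzero $n\in M^{-1}\Z$, with
$\sum_{|n|\le X}|a_n|^2\ll X$. The letter $k$ denotes an integer of either
sign with $k\equiv1\pmod M$. We define $e_k(n)=e(n/k)$ for $n\in\Z$. We
extend $e_k$ and characters modulo $k$ to $M^{-1}\Z$ by inverting $M$
modulo $k$. Put $\tau_k(\chi)=\sum_{x\bmod k}\chi(x)e_k(x)$.

Let $\psi(u(x_1,x_2,x_3))=e(x_1+x_2)$ and
$\cK=L^2(U(\R)\backslash P^*,\psi)$. For $W\in\cK$ put
\[
f_W(\nu,\kappa,\xi)=|\nu|^{-1/2}\,
W\begin{psmallmatrix}0&-\nu/\kappa&\\\kappa&\xi&\\&&1\end{psmallmatrix},
\qquad\text{so that}\qquad
\|W\|^2=\iiint|f_W|^2\,\frac{d\nu}{|\nu|}\,d\kappa\,d\xi.
\]
By Mackey theory, $\cK$ is the sum of two inequivalent irreducible
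representations $\cK_\pm$ of $P^+$, distinguished by the sign of $\nu$. Let
$\cD\subset\cK$ be the space of smooth functions with compact support modulo
$U(\R)$. Let $\cD_0\subset\cD$ be the dense subspace on which $f_W$ has
compact support in $\R^\times\times\R^\times\times\R$.

For a sequence $a$ and $g\in P^+$, define
\[
\phi_{a,W}(g)=\sum_\gamma\sum_n\frac{a_n}{|n|}\,W(\diag(n,1,1)\gamma g).
\]
Here $\gamma$ runs over the matrices in $\SL_2(\Z)$ with first column
congruent to ${}^t(0,1)$ modulo $M$, taken modulo
$\begin{psmallmatrix}1&M\Z\\&1\end{psmallmatrix}$ on the left. These cosets
correspond to the coprime bottom rows $(k,x)$. The function $\phi_{a,W}$ is
left invariant under $P_1(M)=\Gamma_1(M)\ltimes V(\Z)$, and
$W\mapsto\phi_{a,W}$ commutes with right translation by $P^+$.

The Bruhat decomposition of $\gamma$ gives, for $u=u(x_1,x_2,x_3)$,
\begin{gather}
\phi_{a,W}(ut)=X^{-1/2}\sum_k\sum_{x\in\Z}e(kx_3+xx_2)\,
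T_k\bigl(x;(kx_1+x)y'\bigr),\label{theta}\\
T_k(x;\xi)=\one_{(x,k)=1}\sum_n\frac{a_n}{|n|^{1/2}}\,e_k(n\bar x)\,
f_W\Bigl(\frac nX,\frac kQ,\xi\Bigr).\notag
\end{gather}
For any function of the shape \eqref{theta}, with $T_k$ periodic in $x$
modulo $k$, the square of the norm $\|\cdot\|_t$ is
\begin{equation}\label{normt}
\sum_k\frac1{Q|k|}\sum_{x\bmod k}\int_\R|T_k(x;\xi)|^2\,d\xi.
\end{equation}
Unfolding on $P_X$ gives, with a constant $c_M>0$,
\begin{equation}\label{normX}
\langle\phi_{a,W},\phi_{a',W}\rangle_X
=c_M\sum_n\frac{a_n\overline{a'_n}}{|n|}
\iint|f_W(n/X,\kappa,\xi)|^2\,d\kappa\,d\xi.
\end{equation}
So if $W\in\cD$ is tame, every derivative of $\phi_{a,W}$ has tame norm on
$P_X$.

\begin{definition}
A sequence $a$ is \emph{null} if $\langle\phi_{a,W},\Psi\rangle_X$ is small
for all tame $W\in\cD$ and all tame test functions $\Psi$.
\end{definition}

\subsection{The summation formula}
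For a function $v$ on $\R^\times$, let $\widehat v_\pm$ be the Mellin
transform of $v(x)\pm v(-x)$ on $x>0$. Define a unitary operator $\cH_k$ on
$L^2(\R^\times)$ by
\[
\widehat{(\cH_kv)}_\pm(-s)=\chi(-\sgn k)\,\epsilon\,N^s\,
\frac{\overline\gamma_\pm(\frac12-s)}{\gamma_\pm(\frac12+s)}\,
\widehat v_\pm(s),
\]
where $\chi(-1)=\pm1$ and $\epsilon$ belongs to this parity and to $q=|k|$.
It depends only on the sign of $k$, so we may use any nonzero real
subscript.

Choose $\theta\in(0,1)$ so that the multiplier has no pole in
$\Re s\le2\theta$. For $v\in C_c^\infty(\R^\times)$, Stirling's formula and
a contour shift give
\begin{equation}\label{decay}
(x\partial_x)^j\,\cH_k^{\pm1}v(x)\ll_j\min(|x|^{2\theta},|x|^{-3}).
\end{equation}
The implied constant is polynomial in the support and in finitely many
derivatives of $v$.

Extend the coefficients of $F$ evenly to $\Z\setminus\{0\}$, and put
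$b_{m/N}=N^{-1/2}\overline{a_m}$. Set both sequences equal to zero at all
other indices. Mellin inversion, the Phragm\'en--Lindel\"of principle and
\eqref{funceq} give
\begin{equation}\label{summation}
\sum_n\frac{a_n\chi(n)}{|n|^{1/2}}\,v(n)
=\frac{\chi(-1)\tau_k(\chi)^3}{|k|^{3/2}}
\sum_n\frac{b_n\overline\chi(n)}{|n|^{1/2}}\,
\cH_kv\Bigl(\frac n{|k|^3}\Bigr).
\end{equation}
This holds for all large $|k|$, all primitive $\chi$ modulo $k$, and all $v$
such that $v$ or $\cH_kv$ lies in $C_c^\infty(\R^\times)$.

Any two sequences with this property are called a \emph{dual pair}. Let
$\cS$ be the vector space of dual pairs. Everything below is symmetric under
exchanging $a$ with $b$, $\cH_k$ with $\cH_k^{-1}$, and $\iota$ with
$\iota^{-1}$. We state results for one side only.

\section{Lemmas}

\subsection{Initial setup}
Let $p\nmid M$. In a unitary representation of $U(\Q_p)$, let $E_p$ and
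$E'_p$ be the projections onto the vectors fixed by
\[
u(\Z_p,p^{-1}\Z_p,p^{-1}\Z_p)\qquad\text{and}\qquad
u(p^{-1}\Z_p,\Z_p,p^{-1}\Z_p).
\]
Let $\Pi_p$ be the projection onto the $U(\Z_p)$-fixed vectors killed by
both. Let $D_p$ be the complementary projection within the $U(\Z_p)$-fixed
vectors. These operators are convolutions, of total mass $p^{O(1)}$, on the
compact group $u(p^{-1}\Z_p,p^{-1}\Z_p,p^{-2}\Z_p)$. Both $\Pi_p$ and $D_p$
commute with $\iota$. For squarefree $d$ prime to $M$, put
\[
D_d=\prod_{p\mid d}D_p,\qquad
\Pi=\prod_{p\nmid M}\Pi_p,\qquad
\Pi_\Delta=\sum_{d\le\Delta}\mu(d)D_d.
\]

Poisson summation in $x$ turns \eqref{theta} into
\begin{equation}\label{theta2}
X^{-1/2}\sum_k\frac y{|\kappa|}\sum_{z\in\Z}
e\bigl(k(x_3-x_1x_2)-zx_1\bigr)
\int_\R\widehat T_k(z;\xi)\,e(\xi\eta/\kappa)\,d\xi,
\end{equation}
where $\kappa=k/Q$, $\eta=(kx_2+z)y$ and
$\widehat T_k(z)=\sum_{x\bmod k}T_k(x)e_k(-xz)$. The operator $E_p$ keeps
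the terms of \eqref{theta} with $p\mid(k,x)$. The operator $E'_p$ keeps the
terms of \eqref{theta2} with $p\mid(k,z)$.

A function modulo $k$ and its Fourier transform are both supported on units
exactly when the function is a combination of primitive characters. Hence
$\Pi$ projects each $T_k$ onto the span of the primitive characters modulo
$k$. Likewise $D_p$ keeps the characters which are imprimitive at $p$.

Define a unitary operator $\cM$ on $\cK$ by
\[
f_{\cM W}(\nu,\kappa,\eta)=|\kappa|^{-1/2}\int_\R
\bigl(\cH_\kappa f_W(\cdot,\kappa,\xi)\bigr)(\nu/|\kappa|^3)\,
e(\xi\eta/\kappa)\,d\xi.
\]

\subsection{The lemmas}

\begin{lemma}\label{lemma-fe}
Two sequences $a,b$ form a dual pair if and only if
\[
\Pi\phi_{a,W}=\Pi(\phi_{b,\cM W}\circ\iota)\qquad\text{on }U(\R)t
\]
whenever $W$ or $\cM W$ lies in $\cD_0$ and all the $|k|$ that occur exceed
a fixed bound.
\end{lemma}

\begin{proof}
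The primitive part of $\one_{(x,k)=1}e_k(n\bar x)$ is
$\varphi(|k|)^{-1}\sum_\chi\overline\chi(x)\chi(n)\tau_k(\overline\chi)$,
summed over primitive $\chi$. Its Fourier transform is
$\varphi(|k|)^{-1}\sum_\chi\chi(-z)\chi(n)\tau_k(\overline\chi)^2$.

Compare \eqref{theta2} for $\phi_{a,W}$ with \eqref{theta} for
$\phi_{b,\cM W}$ at $\iota(ut)$, and equate the coefficients of $\chi(z)$.
We have $\tau_k(\overline\chi)^2=k^2\tau_k(\chi)^{-2}$ and
$y(Y/X)^{1/2}=Q^{-1/2}$. So the resulting identity is \eqref{summation} for
\[
v(n)=|\kappa|^{-1/2}\int_\R f_W(n/X,\kappa,\xi)\,e(\xi\eta/\kappa)\,d\xi.
\]
Every $v$ allowed in \eqref{summation} arises in this way.
\end{proof}

\begin{lemma}\label{lemma-sieve}
Suppose that $f_W$ vanishes unless $A^{-1}\le|\kappa|\le A$. Suppose also
that $f_W$ and $\partial_\kappa f_W$ are bounded by
$A\min(|\nu|^\theta,|\nu|^{-2})(1+|\xi|)^{-2}$. If $y\ll1$, then
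\[
\|\phi_{a,W}\|_t\ll A^C,\qquad
\|(\Pi-\Pi_\Delta)\phi_{a,W}\|_t\ll_\varepsilon
A^C(QX)^\varepsilon(\Delta^{-1}+y)^{1/2}.
\]
\end{lemma}

\begin{proof}
Use \eqref{normt}. Remove the dependence of the weight on $k$ by writing
$f_W$ as an integral of $\partial_\kappa f_W$, and split $n$ into dyadic
ranges. Replacing $n$ by $Mn$, we are left with coefficients $\alpha_n$ on
integers $0<|n|\le Z$, and with moduli $|k|\le K=AQ$. The first bound
follows from the additive large sieve \cite[Chapter 7]{IK}, whose constant
is $O(K^2+Z)$.

Let $\chi$ modulo $|k|=qd$ be induced by the primitive character $\chi^*$
modulo $q$. The operator $\Pi-\Pi_\Delta$ kills $\chi$ unless $d>\Delta$,
and in that case multiplies it by $O(K^\varepsilon)$. By
\cite[Lemma 3.1.3]{Mi},
\[
\sum_{x\bmod k}\chi(x)e(nx/|k|)
=\tau(\chi^*)\sum_{j\mid(n,d)}j\,\mu(d/j)\,\chi^*(d/j)\,
\overline{\chi^*}(n/j).
\]
By the multiplicative large sieve, these characters contribute to
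$\sum_k\sum_x|T_k|^2$ at most
\[
\ll K^\varepsilon\sum_{\Delta<d\le K}\sum_{j\mid d}\frac{j^2}d
\Bigl(\frac{K^2}{d^2}+\frac Zj\Bigr)\sum_{j\mid n}|\alpha_n|^2
\ll(KZ)^{2\varepsilon}\Bigl(\frac{K^2}\Delta+Z\Bigr)\sum_n|\alpha_n|^2.
\]
The dyadic sums converge because of the decay in $\nu$, and $X/Q^2=y$.
\end{proof}

For $W\in\cD_0$, let $\cM_\Delta W\in\cD_0$ be obtained by multiplying
$f_{\cM W}$ by a smooth cutoff equal to $1$ on
$\Delta^{-1}\le|\nu|\le\Delta$, $|\eta|\le\Delta$. It is tame if $W$ is. By
\eqref{decay}, Lemma~\ref{lemma-sieve} applies to $\cM W$ and to
$\Delta^\theta(\cM W-\cM_\Delta W)$. Thus, for $y'\ll1$,
\begin{equation}\label{cutoff}
\|\phi_{b,\cM W}-\phi_{b,\cM_\Delta W}\|_{\iota(t)}\le B\Delta^{-\theta},
\end{equation}
with $B$ bounded if $W$ is fixed.

Let $\mathbf e$ denote the average over the closure of $P_1(M)$ in $P(\A_f)$.
For $p\nmid M$ put
\[
R_p=\mathbf eD_p,\qquad
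r_p(n)=\begin{cases}1/(p+1),&p\mid n,\\1/(p^3-p),&p\nmid n.\end{cases}
\]
Define $R_\ell$ and $r_\ell(n)$ for $\ell$ prime to $M$ by complete
multiplicativity. Put
\[
a^\flat_n=a_n\prod_{p\nmid M}(1-r_p(n)).
\]

\begin{lemma}\label{lemma-mult}\hspace{1pt}
\begin{itemize}
\item[(i)] Let $w$ be a $P(\Z_p)$-fixed vector in a unitary representation
of $P(\Q_p)$, with $E_pw=0$. Then $\|D_pw\|^2\le\|w\|^2/(p+1)$.
\item[(ii)] For $W\in\cD$ we have
$\mathbf e\Pi\phi_{a,W}=\phi_{a^\flat,W}$. If $W$ is tame, then
\[
\|(\Pi-\Pi_\Delta)\phi_{a,W}\|_X\le B\Delta^{-c},\qquad
\Bigl\|\phi_{a,W}-\sum_{\ell\le\Delta}R_\ell\phi_{a^\flat,W}\Bigr\|_X
\le B\Delta^{-c}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi_p$ be the standard character of $\Q_p$. For $n\in\Q_p$, let $I_n$
be the representation of $P(\Q_p)$ induced from $\psi_p(nx_1+x_2)$. We
identify $U\backslash P$ with the set of nonzero bottom rows $(k,x)$.

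A $P(\Z_p)$-fixed vector of $I_n$ is supported on integral rows. If $E_p$
kills it, then it is supported on primitive rows. Such vectors therefore
form a line $\mathbb Cw_n$ when $n\in\Z_p$, and vanish otherwise. Since
$P(\Z_p)$ normalizes $V(p^{-1}\Z_p)$, the $P(\Z_p)$-average of $D_pw_n$
lies on this line. It equals $w_n$ times $\|D_pw_n\|^2/\|w_n\|^2$.

For fixed $k$, the vector $w_n$ is the function $\psi_p(n\bar x/k)$ on the
units $x$ modulo $k$, and $D_p$ takes its imprimitive part. If $p\mid n$,
this part is everything when $p\mid k$, and nothing otherwise. The rows with
$p\mid k$ form a proportion $1/(p+1)$ of all primitive rows. If $p\nmid n$,
the imprimitive part vanishes unless $p$ exactly divides $k$. Such rows form
a proportion $(p-1)/(p^2+p)$, and on them it carries the fraction
$(p-1)^{-2}$ of the mass. In both cases the ratio is $r_p(n)$.

By Mackey theory, the orthogonal complement of the $V(\Q_p)$-fixed vectors
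in any unitary representation is a direct integral of the $I_n$. This
proves (i).

Adelically, the $n$th term of $\phi_{a,W}$ is the sum over
$U(\Q)\backslash P(\Q)$ of a pure tensor whose component at $p\nmid M$ is
$w_n$. Hence $\mathbf eD_d$ and $R_\ell$ multiply $a_n$ by $r_d(n)$ and
$r_\ell(n)$. This gives the first assertion of (ii).

Next, $D_dD_{d'}=D_{[d,d']}$ and
$\sum_\ell r_\ell(n)=\prod_p(1-r_p(n))^{-1}$. By \eqref{normX}, both
estimates therefore follow from
\[
\sum_{\ell>\Delta}3^{\omega(\ell)}r_\ell(n)
\le\Delta^{-1/2}\sum_\ell3^{\omega(\ell)}\ell^{1/2}r_\ell(n)
\ll_\varepsilon\Delta^{-1/2}|n|^\varepsilon.\qedhere
\]
\end{proof}

We now compare $U(\R)t$ with $P_X$. Let
$h\in C_c^\infty(U(\R)\backslash P(\R))$ be nonnegative, of integral $1$,
positive at the identity and supported near it. We represent the points of
its support by lower triangular $s\in\SL_2(\R)$. For a left
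$U(\Z)$-invariant function $\Theta$ on $P_X$, put
\[
\cA\Theta(g)=c'_M\,y\sum_{\gamma\in U(\Z)\backslash P_1(M)}
h(t^{-1}\gamma g)\Theta(\gamma g).
\]
The constant $c'_M$ is chosen so that unfolding gives
\begin{equation}\label{unfold}
\langle\cA\Theta,1\rangle_X
=\int h(s)\,\langle\Theta(\cdot\,s),1\rangle_t\,ds.
\end{equation}
The function $h$ is fixed, except in the proof of (iii) below.

\begin{lemma}\label{lemma-horo}
Let $X^{-O(1)}\le y\ll1$. Let $\Omega\subset P_X$ be $P_1(M)$-invariant, and
let $\Omega^+$ be its unit neighbourhood.
\begin{itemize}
\item[(i)] We have
$\|\one_\Omega\cA\Theta\|_X\ll\sup_s\|(\one_\Omega\Theta)(\cdot\,s)\|_t$.
For every smooth $\Theta$ of level $L$,
\[
\|\one_\Omega\Theta\|_t\ll L^C\sum_\partial
\|\one_{\Omega^+}\partial\Theta\|_X,
\]
where $\partial$ runs over the derivatives along $P(\R)$ of order at most
$3$.
\item[(ii)] If $\Theta$ is $U(\Z)$-invariant of level $L$ and
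$y\hgt_2(g)\le1$, then
\[
\cA\Theta(g)-\mathbf e\Theta(g)\ll
L^C\|h\|_{C^1}(y\hgt_2(g))^{1/2}(\log X)
\max_{\gamma\in P_1(M)}|\Theta(\gamma g)|.
\]
\item[(iii)] Suppose that $y$ is small, that $\Theta$ has tame level, and
that each derivative of $\Theta$ has tame norm on $P_X$. Then
$\langle\Theta,1\rangle_t-\langle\Theta,1\rangle_X$ is small.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the bottom rows of the $\SL_2$-parts of $t^{-1}\gamma g$. They are
the primitive vectors, in one class modulo $M$, of a plane lattice. This
lattice has covolume $y$ and second minimum
$\rho\asymp(y\hgt_2(g))^{1/2}$. It has $O(1+1/y)$ primitive vectors in a
bounded set, so $\cA1\ll1$. Now \eqref{unfold} and Cauchy--Schwarz give the
first part of (i). For the second part, apply Sobolev's inequality on a small
ball around each $ut$, and then use \eqref{unfold} and $\cA1\ll1$.

For (ii), we may assume that $M\mid L$. Then $\Theta(\gamma g)$ depends only
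on the bottom row modulo $L$. In each class, detect primitivity by M\"obius
inversion. The sum of $h$ over the nonzero vectors divisible by $j$ differs
from its expected value by $O(\|h\|_{C^1}\rho/jy)$. This sum is empty for
$j\gg\rho/y$. Summing over $j$ gives the same main term in every class, with
error $O(\|h\|_{C^1}\rho y^{-1}\log X)$. This proves (ii).

For (iii), first average $\Theta$ over $U(\Z)$. Then take $h$ of radius
$y^c$, with $c$ small. By (i), the right side of \eqref{unfold} differs from
$\langle\Theta,1\rangle_t$ by a small amount. On the left side, apply (ii)
where $\hgt_2\le y^{-1/2}$. The remaining set has measure $O(y^{1/2})$, so
its contribution is small by Cauchy--Schwarz.
\end{proof}

The next lemma expresses $a$ at scale $X$ through $b$ at scale $Y$. It plays
the role of the asymptotic large sieve \cite{CIS}, and it is also local in
the space of lattices.

We call $W$ \emph{sectorial} if it is supported where $|\xi|\le2|\kappa|$.
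Every tame $W\in\cD$ is the sum of a tame sectorial function and a right
$\mathrm{SO}(2)$-translate of another. Both heights are
$\mathrm{SO}(2)$-invariant, so we may always reduce to sectorial $W$.

\begin{lemma}\label{lemma-transfer}
Let $(a,b)\in\cS$, let $W\in\cD$ be tame and sectorial, and let $H\ge1$ be
tame. Suppose that $y\le(H\Delta)^{-C}$ and $y'\le\Delta^{-1}$, with $C$
sufficiently large. Put
\[
W_s=\cM_\Delta(W(\cdot\,s)),\qquad
\Theta(uts)=\Pi_\Delta(\phi_{b,W_s}\circ\iota)(ut).
\]
Then $\|\Theta(\cdot\,s)\|_t\le B$ and
\[
\|\one_{\hgt_2\le H}\,(\phi_{a^\flat,W}-\cA\Theta)\|_X\le B\Delta^{-c}.
\]
\end{lemma}

\begin{proof}
Each of the following replacements costs $B\Delta^{-c}$. By
Lemma~\ref{lemma-mult}, replace $\phi_{a^\flat,W}$ by
$\mathbf e\Pi_\Delta\phi_{a,W}$. Each $D_d\phi_{a,W}$ has level $Md^{O(1)}$,
so Lemma~\ref{lemma-horo}(ii) lets us replace this by
$\cA\Pi_\Delta\phi_{a,W}$ on $\hgt_2\le H$.

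By Lemma~\ref{lemma-horo}(i), we may now work on $U(\R)t$ with
$W(\cdot\,s)\in\cD_0$. Replace $\Pi_\Delta$ by $\Pi$, using
Lemma~\ref{lemma-sieve}. Since $Q\ge X^{1/2}$, Lemma~\ref{lemma-fe} applies
and takes us from $a$ to $b$. Return from $\Pi$ to $\Pi_\Delta$ by
Lemma~\ref{lemma-sieve} at $\iota(t)$.

Finally, replace $\cM$ by $\cM_\Delta$ using \eqref{cutoff}. Here
$\Pi_\Delta$ has norm at most $B$ on the functions involved, by the divisor
bound for $k$. The same remark gives $\|\Theta(\cdot\,s)\|_t\le B$.
\end{proof}

\begin{lemma}\label{lemma-pairs}
In Lemma~\ref{lemma-transfer}, suppose that $b$ is null and that $1/y$ is
tame. Then
\[
\|\one_{\hgt\le H}\,\cA\Theta\|_X^2\le By+\text{\rm small}.
\]
\end{lemma}

\begin{proof}
Put $R=X^{1/6}$, so that $Y=R^{3+o(1)}$. Choose a tame test function
$0\le\omega\le1$ of level $1$ which equals $1$ on $\hgt\le CH$. Multiplying
$\Theta(uts)$ by $\omega(ut)$ does not change the left side. After doing so,
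we drop $\one_{\hgt\le H}$ and expand the square. By \eqref{unfold}, the
diagonal terms contribute at most $By$.

The other terms are indexed by the nontrivial double cosets of $U(\Z)$ in
$P_1(M)$. Those which contribute are represented by matrices
$\sigma=\begin{psmallmatrix}*&*\\c_0&d_0\end{psmallmatrix}\in\SL_2(\Z)$ with
$c_0\ne0$ and entries $O(1/y)$. Each has stabilizer $V(\Z)$. Unfold each term
and expand $\Pi_\Delta$. We obtain a combination, of tame total mass, of the
means
\[
I=\operatorname*{mean}_{v\in V(\R)}\Theta_1(vg_0)\,
\overline{\Theta_2(\sigma vg_0)},\qquad g_0=\diag(R^{-1}A,R^2).
\]
Here $A\in\SL_2(\R)$ has tame entries. The functions $\Theta_1$ on
$P'(\R)g_0$ and $\Theta_2$ on $P'(\R)\sigma g_0$ are bounded right translates
of functions $\omega\cdot D_d(\phi_{b,W_s}\circ\iota)$.

These two functions have a common tame level $L$. They are supported in tame
height, and their derivatives have tame norms. Since $b$ is null, their
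inner products with tame test functions are small. We prove that $I$ is small
by \eqref{principle}, with a new parameter $\Delta_1$. Let $B_1$ denote tame
quantities independent of $\Delta_1$.

We first extend $\Theta_1$ to $G$. Put $w=g^{-1}e_1/R$, and let $w_1$ be its
value at $g_0$. For $w$ near $w_1$, write $g=pg_0j(w)$, where $p\in P'(\R)$
and $j$ is a smooth local section with $j(w_1)=1$. Set
$\Theta_1(g)=\rho(w)\Theta_1(pg_0)$, for a tame cutoff $\rho$ with
$\rho(w_1)=1$. Extend $\Theta_2$ in the same way.

On the $V$-orbits near $g_0$ and $\sigma g_0$, these functions and their
first derivatives have mean square at most $B_1$. This follows from
Sobolev's inequality as in Lemma~\ref{lemma-horo}(i). Passing from a
$U$-orbit to a $V$-orbit costs only the tame factor $L/y$.

We may therefore average $g_0$ on the right against a bump function of
radius $1/\Delta_1$, with error $B_1/\Delta_1$. The group $V$ is the
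stabilizer of the pair $(e_1,\sigma^{-1}e_1)$, and conjugation by $g_0^{-1}$
multiplies its Haar measure by $R^6$. So the averaged quantity is
\begin{equation}\label{pairs}
R^{-6}\int_{\Gamma(L)\backslash G}\ \sum_{\gamma\in V(L)\backslash\Gamma(L)}
\Theta_1(\gamma g)\,\overline{\Theta_2(\sigma\gamma g)}\,
K\Bigl(\frac{g^{-1}f}R,\frac{g^{-1}f'}R\Bigr)\,dg.
\end{equation}
Here $f=\gamma^{-1}e_1$ and $f'=\gamma^{-1}\sigma^{-1}e_1$. The kernel $K$ is
a tame function on $\R^3\times\R^3$, bounded by $B_1\Delta_1^C$ and
supported on independent pairs. We may assume that $|g|\le B_1$, so that
$|f|,|f'|\le B_1R$.

The value $\Theta_1(\gamma g)$ depends only on $f$ and $g$, and we call it
$\alpha_g(f)$. Similarly $\Theta_2(\sigma\gamma g)=\beta_g(f')$. Extend both
by zero to $\Z^3$. By unfolding, $R^{-3}\sum_f|\alpha_g(f)|^2$ and
$R^{-3}\sum_{f'}|\beta_g(f')|^2$ have integral at most $B_1$.

The cosets $\gamma$ correspond bijectively to the pairs
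$(f,f_2)=(\gamma^{-1}e_1,\gamma^{-1}e_2)$ which are congruent to $(e_1,e_2)$
modulo $L$ and for which $f\times f_2$ is primitive. Moreover
$f'=d_0f-c_0f_2$. So, apart from primitivity, the pair $(f,f')$ is subject
only to congruences modulo $c_0L$.

We replace the primitivity condition by the weight
$\sum_{\ell\mid f\times f_2,\ \ell\le\Delta_2}\mu(\ell)$. The error is at
most $B_1$, and it is supported on pairs for which $f\times f'$ is nonzero
and divisible by some $\ell>\Delta_2$.

To count these pairs, fix a primitive $f$ and project $\Z^3$ orthogonally
along it. The image is a lattice of covolume $1/|f|$ with second minimum at
most $1$. It has $\ll B_1|f|(R^2/\ell^2+R/\ell)$ nonzero points of length at
most $B_1R$ that are divisible by $\ell$. Each of them has $\ll B_1R/|f|$
relevant preimages $f'$. Summing over $\Delta_2<\ell\le B_1R^2$, we find at
most $B_1(R^3/\Delta_2+R^2)$ exceptional $f'$. The same holds with $f$ and
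$f'$ exchanged. By Schur's test, \eqref{pairs} changes by at most
\[
B_1\Delta_1^C(\Delta_2^{-1}+R^{-1}).
\]
We take $\Delta_2=\Delta_1^{C+1}$.

For each $\ell\le\Delta_2$, split $f$ and $f'$ into classes modulo
$L'=|c_0|L\ell$. Separate the variables in $K$ by Fourier inversion.
Frequencies beyond a suitable tame bound contribute at most $B_1/\Delta_1$.
What remains is a combination, of tame total mass, of inner products
$\langle S,S'\rangle$, where
\[
S(g)=R^{-3}\sum_{f\equiv f_0\ (L')}\alpha_g(f)\,e(\zeta\cdot g^{-1}f/R)
\]
with $\zeta$ tame, and $S'$ is formed likewise from $\beta_g$.

By Cauchy--Schwarz and unfolding, all derivatives of $S$ and $S'$ have tame
norms. By Sobolev's inequality, they are tame test functions. The primitive
vectors in a class modulo $L'$ form one $\Gamma(L')$-orbit. So for any tame
test function $\Psi$, the product $\langle S,\Psi\rangle$ unfolds to an
integral over $w$, of tame mass, of inner products on $P'(\R)g_0$ of
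$\Theta_1$ with translates of $\Psi$. These are small. Taking $\Psi=S'$
completes the proof.
\end{proof}

The last lemma recovers a spherical vector from its primitive part. It uses
bounded generation in the manner of \cite{Sh}.

\begin{lemma}\label{lemma-glue}
There is an absolute constant $p_0$ with the following property. Let
$p>p_0$, and consider an irreducible unitary representation of
$\SL_3(\Q_p)$. Let $w$ be fixed by $P(\Z_p)$ and $w'$ by $P'(\Z_p)$, and
suppose that $\Pi_pw=\Pi_pw'$. Then $\Pi_pw=\Pi_p\xi$ for some vector $\xi$
fixed by $K_p=\SL_3(\Z_p)$.
\end{lemma}

\begin{proof}
The $K_p$-fixed vectors form a space of dimension at most one. Let
$\mathbf k$ be the projection onto it. For $\xi$ in this space put
\[
w_1=(1-E_p)(w-\xi),\qquad w_1'=(1-E'_p)(w'-\xi).
\]
These vectors are fixed by $P(\Z_p)$ and $P'(\Z_p)$ respectively, and
$\Pi_pw_1=\Pi_pw'_1=\Pi_p(w-\xi)$. Choose $\xi$ to minimize
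$\|w_1\|^2+\|w'_1\|^2$. Then $\mathbf k(w_1+w'_1)=0$.

Put $\delta=\|w_1-w'_1\|$, so that $\|\mathbf kw_1\|\le\delta/2$. Every
element of $P(\Z_p)\cup P'(\Z_p)$ moves $w_1$ by at most $2\delta$. These two
groups contain all elementary matrices except those in position $(3,1)$,
which are commutators of the others. By Gaussian elimination, every element
of $K_p$ is a product of boundedly many elementary matrices. Hence
$\|w_1-\mathbf kw_1\|\ll\delta$. The same holds for $w'_1$, and so
\[
\|w_1\|+\|w'_1\|\ll\delta=\|D_p(w_1-w'_1)\|
\le\frac{\|w_1\|+\|w'_1\|}{\sqrt{p+1}},
\]
by Lemma~\ref{lemma-mult}(i). The implied constant is absolute, so $w_1=0$
for large $p$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

\subsection{Cusp forms attached to a dual pair}
Let $(a,b)\in\cS$. For a bounded function of $X$, let $\LIM$ denote the limit
of its averages $(\log T)^{-1}\int_1^T(\cdot)\,dX/X$, as the integer $T$
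tends to infinity along a fixed free ultrafilter. For $W\in\cD$ and a test
function $\Psi$, put
\[
\langle JW,\Psi\rangle=\LIM\,\langle\Pi\phi_{a,W},\Psi\rangle_X.
\]
We have $\sum_{|n|\le T}|a_n|^2/|n|\ll\log T$. By \eqref{equi} and
\eqref{normX}, the right side is therefore $O(\|W\|\,\|\Psi\|)$. So $J$
extends to a bounded operator $\cK\to\cL$, which depends linearly on $a$. It
is $P^+$-equivariant because $\LIM$ is invariant under dilations. Define
$J'$ in the same way from $b$.

\begin{proposition}\label{prop-match}
For all $W\in\cK$ we have $JW=(J'\cM W)\circ\iota$.
\end{proposition}

\begin{proof}
Take $t=t(X^{-1/3},X^{-1/3})$, so that $Y=X$. Fix $W\in\cD_0$ and $\Psi$. In
the difference
\[
\langle\Pi\phi_{a,W},\Psi\rangle_X-\langle\Pi\phi_{a,W},\Psi\rangle_t,
\]
replacing $\Pi$ by $\Pi_\Delta$ costs $B\Delta^{-c}$, by
Lemmas~\ref{lemma-sieve} and~\ref{lemma-mult}. The difference is then small
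by Lemma~\ref{lemma-horo}(iii). By \eqref{principle},
\[
\langle JW,\Psi\rangle=\LIM\,\langle\Pi\phi_{a,W},\Psi\rangle_t.
\]
The same formula holds for $J'$ and $\cM_\Delta W$, with $\Delta$ fixed.
Letting $\Delta\to\infty$ and using \eqref{cutoff}, we obtain it for $J'$ and
$\cM W$. Lemma~\ref{lemma-fe} now gives the assertion on the dense subspace
$\cD_0$.
\end{proof}

\begin{proposition}\label{prop-cusp}
We can write $J=\Pi\Phi$, where $\Phi:\cK\to\cL$ depends linearly on $(a,b)$
and lies in a fixed finite-dimensional space of operators. Its values are
cuspidal, of level a fixed power of $M$. The two operators
\[
\Phi\qquad\text{and}\qquad
\Phi':W'\longmapsto(\Phi\cM^{-1}W')\circ\iota^{-1}
\]
are $P^+$-equivariant. Their values are left invariant under $P_1(M)$, and
are multiplied by $e(1/M)$ under left translation by $u(0,0,1/M)$.
\end{proposition}

\begin{proof}
Let $\iota^{-1}(P^+)$ act on $\cK$ through $\iota$ and $\cM$. By
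Proposition~\ref{prop-match}, $J$ intertwines the actions of both $P^+$ and
$\iota^{-1}(P^+)$. These groups generate $G$, so the closure of $J\cK$ is
$G$-stable.

Under the free product of the two groups, $\cK$ has length at most two. By
polar decomposition, the closure of $J\cK$ is therefore a sum of at most two
irreducible representations of $G$. They have infinite dimension, and they
belong to a list of at most two classes which does not depend on $(a,b)$. In
particular $J\cK$ lies in the discrete spectrum. The residual spectrum of
$\GL_3$ consists of characters \cite{MW}, so $J\cK$ is cuspidal.

The projection $\Pi$ does not involve the primes dividing $M$. At those
primes, $JW$ therefore inherits the transformation laws of $\phi_{a,W}$ and
of $\phi_{b,\cM W}\circ\iota$. These include the law under $u(0,0,1/M)$.
They also include invariance under the closures of $P_1(M)$ and
$\iota^{-1}(P_1(M))$ in $\prod_{p\mid M}K_p$. The group generated by these
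closures contains all elementary matrices congruent to $1$ modulo $M^2$, so
it is open.

Now let $p\nmid M$, and omit the factor $\Pi_p$ from the definitions of $J$
and $J'$. This produces vectors $w$ and $w'$, fixed by $P(\Z_p)$ and
$P'(\Z_p)$, with $JW=\Pi_pw=\Pi_pw'$.

Fix a decomposition of the cuspidal part of $\cL$ into irreducible
representations $\sigma=\sigma_\infty\otimes\sigma_M\otimes\sigma^M$. Suppose
that $J$ has a nonzero component in $\sigma$. By Lemma~\ref{lemma-glue}, each
$\sigma_p$ with $p\nmid M$ has a spherical unit vector $\xi_p$. Moreover, the
values of this component are fixed by the projection of $\sigma_p$ onto the
line $\mathbb C\Pi_p\xi_p$. That projection sends $\xi_p$ to $\Pi_p\xi_p$. So
the product of all these projections has image $\mathbb C\Pi\xi$, where
$\xi=\bigotimes_{p\nmid M}\xi_p$. The component thus takes values in
$\sigma_\infty\otimes\sigma_M\otimes\Pi\xi$.

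Define the corresponding component of $\Phi$ by replacing $\Pi\xi$ with
$\xi$. This commutes with $G$ and with the groups at the primes dividing $M$,
so all the transformation laws are preserved. The level is bounded and
$\sigma_\infty$ lies in a finite list. By Harish-Chandra's finiteness
theorem, only finitely many $\sigma$ can occur, and $\Phi$ lies in a
finite-dimensional space.
\end{proof}

We now read off sequences from $\Phi$. Let $\pi_\infty$ be an irreducible
unitary generic representation of $\GL_3(\R)$. We need two facts about it.
Restriction of Whittaker functions to the mirabolic subgroup identifies
$\pi_\infty$ unitarily with $\cK$ \cite{JS,Ba}. Under this identification,
$\cD$ consists of smooth vectors \cite{J}.

View $\Gamma(L)\backslash G$ as one component of
$\GL_3(\Q)\R_{>0}\backslash\GL_3(\A_\Q)$ at level $L$, and extend functions
by zero. Then $\Phi$ takes values in a finite sum of cuspidal representations
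$\pi$ of $\GL_3(\A_\Q)$, unramified outside $M$ and with central characters
of finite order. By Schur's lemma, its $\pi$-component is
\[
W\longmapsto W_+\otimes W_{\pi,+}+W_-\otimes W_{\pi,-}.
\]
Here $W_\pm\in\cK_\pm$ are the components of $W$, and $W_{\pi,\pm}$ lie in
the Whittaker model of the finite part of $\pi$. In particular, $\Phi W$ is
a smooth cusp form for $W\in\cD$.

Suppose that $W$ is continuous and $\Phi W$ is smooth. The Whittaker
expansion on $P^+$ reads
\begin{gather}
\Phi W(g)=\sum_\gamma\sum_{m\ge1}\sum_{n\in\Q^\times}
\frac{A_\gamma(m,n)}{|mn|}\,W(\diag(mn,m,1)\gamma g),\label{expansion}\\
A_\gamma(m,n)=|mn|\sum_\pi W_{\pi,\sgn n}(\diag(mn,m,1)\gamma).\notag
\end{gather}
Here we take one $\gamma\in\SL_2(\Z)$ for each primitive bottom row.

The law under $u(0,0,1/M)$ shows that only terms with
$m\gamma_{21}\equiv1\pmod M$ occur. For $m=1$ we may thus take
$\gamma\in\gamma_0\Gamma_1(M)$, where
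$\gamma_0=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$. Put
\[
a^\Phi_n=A_{\gamma_0}(1,n).
\]
By $P_1(M)$-invariance, $a^\Phi$ is supported on $M^{-1}\Z$, and the terms of
\eqref{expansion} with $m=1$ add up to $\phi_{a^\Phi,W}$. Cusp forms are
bounded, so \eqref{normX} shows that $a^\Phi$ is a sequence in our sense.
Define $b^\Phi$ in the same way from $\Phi'$.

\begin{proposition}\label{prop-back}
The pair $(a^\Phi,b^\Phi)$ lies in $\cS$. If $a^\Phi=0$, then $J=0$.
\end{proposition}

\begin{proof}
A term of \eqref{expansion} with $p\mid m$ is fixed by $E_p$, so $\Pi$ kills
it. If $W$ or $\cM W$ lies in $\cD_0$, then both are continuous and $\Phi W$
is smooth. Hence, on $U(\R)t$,
\[
\Pi\phi_{a^\Phi,W}=\Pi\Phi W=\Pi(\phi_{b^\Phi,\cM W}\circ\iota).
\]
Lemma~\ref{lemma-fe} gives the first assertion.

For $(m,M)=1$ we have
\[
\sum_{|n|\le x}|A_\gamma(m,n)|^2\le c_mx,\qquad\text{where}\quad
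\sum_mc_mm^{-2}<\infty.
\]
Away from $M$, this follows from the Hecke relation
$A_\pi(m,n)=\sum_{d\mid(m,n)}\mu(d)A_\pi(m/d,1)A_\pi(1,n/d)$ and the
Rankin--Selberg bound. At the primes dividing $M$, it follows from the square
integrability of the Kirillov model.

Suppose that $a^\Phi=0$, and let $W\in\cD$. The expansion of
$\Psi_z=\prod_{p\le z,\,p\nmid M}(1-E_p)\,\Phi W$ contains only terms with
$m>z$. Unfolding as in \eqref{normX}, we get
\[
\|\Psi_z\|_X^2\ll\frac1X\sum_{\gamma\in\SL_2(\Z)/\Gamma_1(M)}\ \sum_{m>z}\
\sum_{|n|\ll X/m^2}|A_\gamma(m,n)|^2\ll\sum_{m>z}\frac{c_m}{m^2}.
\]
By \eqref{equi}, $\|\Psi_z\|\to0$ as $z\to\infty$. Since $JW=\Pi\Psi_z$ for
every $z$, we conclude that $J=0$.
\end{proof}

\subsection{A dual pair is determined by its limit}

\begin{proposition}\label{prop-null}
If $J=0$, then $a$ and $b$ are null.
\end{proposition}

\begin{proof}
Put $L_X(W,\Psi)=\langle\phi_{a^\flat,W},\Psi\rangle_X$. We claim that, for
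tame $W$ and $\Psi$,
\begin{equation}\label{slow}
L_{X'}(W,\Psi)-L_X(W,\Psi)\quad\text{is small whenever }X\le X'\le2X.
\end{equation}
Choose $t\in P_{X'}$ with $\iota(t)\in P_X$, so that
$y\asymp y'\asymp X^{-1/3}$. Apply Lemma~\ref{lemma-transfer} with
$H=\Delta$. The set $\hgt_2>\Delta$ has measure $O(1/\Delta)$, so
\eqref{unfold} gives
\[
L_{X'}(W,\Psi)=\int h(s)\,\bigl\langle\phi_{b,W_s}\circ\iota,\
\Pi_\Delta\mathbf e\Psi(\cdot\,s)\bigr\rangle_t\,ds+O(B\Delta^{-c}).
\]
Apply $\iota$ and Lemma~\ref{lemma-horo}(iii). Up to a small error, each inner
product becomes one over $P_X$, and this does not depend on $X'$. So
\eqref{slow} follows from \eqref{principle}.

For fixed $W$ and $\Psi$, summing \eqref{slow} over dyadic steps shows that
$L_X(W,\Psi)$ converges. By Lemma~\ref{lemma-mult}(ii), its limit is
$\langle JW,\mathbf e\Psi\rangle=0$.

Now suppose that $|L_X(W,\Psi)|\ge X^{-o(1)}$ along a sequence, for some tame
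data. Since the limit vanishes, for each $X$ there is a $j\ge0$ with
\[
|L_{2^{j+1}X}(W,\Psi)-L_{2^jX}(W,\Psi)|\ge X^{-o(1)}(j+1)^{-2}.
\]
The data are also tame relative to $2^jX$, so this contradicts \eqref{slow}.
Thus $a^\flat$ is null.

For tame $\ell$, the adjoint of $R_\ell$ preserves tame test functions. So
$a$ is null, by Lemma~\ref{lemma-mult}(ii) and \eqref{principle}. Finally,
$J'=0$ by Proposition~\ref{prop-match}, so $b$ is null as well.
\end{proof}

\begin{proposition}\label{prop-zero}
If $(a,b)\in\cS$ and both sequences are null, then $a=b=0$.
\end{proposition}

\begin{proof}
For $\beta\ge0$, let $(\mathrm S_\beta)$ be the following statement: for all
tame $W\in\cD$ and tame $H$, the functions $\phi_{a,W}$ and $\phi_{b,W}$ have
small norm on
\[
\{g\in P_X:\ \hgt_2(g)\le H,\ \hgt(g)\le HX^\beta\}.
\]
The operator $R_\ell$ is a combination, of mass $\ell^{O(1)}$, of translations
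which change heights by at most $\ell^{O(1)}$. By Lemma~\ref{lemma-mult}(ii)
and \eqref{principle}, it is therefore enough to check $(\mathrm S_\beta)$ for
$a^\flat$ and $b^\flat$.

Take $y=(H\Delta)^{-C}$ in Lemmas~\ref{lemma-transfer} and~\ref{lemma-pairs}.
Together with \eqref{principle}, they give $(\mathrm S_0)$.

It follows that $(\mathrm S_\beta)$ holds for some $\beta>0$. Otherwise, for
each $j$, pick a term far out in a counterexample to $(\mathrm S_{1/j})$. We
may arrange that its norm is at least $X^{-1/j}$, and that $H$, the support of
$W$ and the first $j$ derivatives of $W$ are bounded by $X^{1/j}$. These terms
form a counterexample to $(\mathrm S_0)$.

Next, $(\mathrm S_\beta)$ implies $(\mathrm S_{2\beta})$. Apply
Lemma~\ref{lemma-transfer} with $y'=1/\Delta$, so that $Y=X^2\Delta^{-3}$. By
Lemma~\ref{lemma-horo}(i), we must bound
$\Pi_\Delta(\phi_{b,W_s}\circ\iota)$ on the part of $U(\R)t$ where
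$\hgt\ll HX^{2\beta}$. The operator $\Pi_\Delta$ is a combination, of tame
mass, of translations by elements of $U(\Q)$ with tame denominators. So it is
enough to bound $\phi_{b,W_s}$ on the part of $U(\R)\iota(t)\subset P_Y$ where
$\hgt\le Y^{\beta+o(1)}$. On this orbit $\hgt_2\le\Delta$. The required norm
is thus small, by Lemma~\ref{lemma-horo}(i) and $(\mathrm S_\beta)$ at scale
$Y$.

Hence $(\mathrm S_\beta)$ holds for every $\beta$. For large $\beta$ the
condition on $\hgt$ is empty. So $\phi_{a,W}$ and $\phi_{b,W}$ have small norm
on $\hgt_2\le H$.

We now return to the coefficients. Put
\[
m(X)=\sum_{X\le|n|\le2X}\frac{|a_n|^2+|b_n|^2}{|n|}.
\]
Fix $W\in\cD_0$ with $f_W=v(\nu)v_1(\kappa)v_2(\xi)$, where $v_1=1$ on $[1,2]$
and $v_2\ne0$. Take $y'=C_0$, a large constant, so that $Q=C_0X$ and
$Y=C_0^3X^2$. Let $\alpha_n=a_n|n|^{-1/2}v(n/X)$. For a prime $k\ge Q$,
\begin{equation}\label{lower}
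\sum_{\chi\ne\chi_0\bmod k}\Bigl|\sum_n\alpha_n\chi(n)\Bigr|^2
=(k-1)\sum_n|\alpha_n|^2-\Bigl|\sum_n\alpha_n\Bigr|^2
\ge\frac k2\sum_n|\alpha_n|^2.
\end{equation}
Keep only the primes $k\in[Q,2Q]$ in \eqref{normt}, and apply
Lemma~\ref{lemma-fe}. This gives
\begin{equation}\label{double}
\sum_n|\alpha_n|^2\ll(\log X)\,\|\Pi\phi_{a,W}\|_t^2
\le(\log X)\,\|\phi_{b,\cM W}\|_{\iota(t)}^2.
\end{equation}
On $U(\R)\iota(t)$ the height $\hgt_2$ is bounded. So the right side is small,
by \eqref{cutoff}, Lemma~\ref{lemma-horo}(i) and \eqref{principle}. By
symmetry, $m(X)\ll X^{-\delta}$ for some $\delta>0$.

Now choose an even $v\ne0$ whose Mellin transform cancels the poles of the
multiplier of $\cH_k$ in $\Re s\le2$. Such a $v$ is obtained by applying a
polynomial in $x\partial_x$ to any even function in $C_c^\infty(\R^\times)$.
Then \eqref{decay} holds for $\cH_kv$ with $|x|^2$ in place of
$|x|^{2\theta}$. If $\delta\le2$, the large sieve, applied as in
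Lemma~\ref{lemma-sieve}, gives
\[
\|\phi_{b,\cM W}\|_{\iota(t)}\ll\sum_{j\in\Z}4^{-|j|}\,m(2^jY)^{1/2}
\ll Y^{-\delta/2}.
\]
By \eqref{double} and symmetry, $m(X)\ll X^{-2\delta}\log X$. After finitely
many repetitions we reach $\delta>2$, and then
$\sum_n|b_n||n|^{-1/2}<\infty$.

Finally, fix any $v\in C_c^\infty(\R^\times)$ in \eqref{summation}, and let
$k\to\infty$ through primes. The right side tends to $0$, uniformly in $\chi$.
By \eqref{lower} with $X=1$, we get $a_nv(n)=0$ for all $n$. Thus $a=0$, and
by symmetry $b=0$.
\end{proof}

\subsection{Conclusion of the proof of the main theorem}
By Propositions~\ref{prop-null} and~\ref{prop-zero}, the map $(a,b)\mapsto J$
is injective. So $\cS$ has finite dimension, by Proposition~\ref{prop-cusp}.
By Proposition~\ref{prop-back}, the map $(a,b)\mapsto(a^\Phi,b^\Phi)$ is an
injective endomorphism of $\cS$. It is therefore surjective.

In particular, the coefficients of $F$ are of the form $a^\Phi$. That is,
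\[
a_n=n\sum_\pi W_\pi(\diag(n,1,1))\qquad(n\in\Q_{>0}),
\]
for finitely many Whittaker functions $W_\pi$ at the finite places. Expand
$x\mapsto W_\pi(\diag(x,1,1))$ in characters $\eta$ of $\widehat\Z^\times$.
Then $F(s)$ becomes a finite sum of $\GL_3\times\GL_1$ zeta integrals over
$\A_f^\times$. By \cite{JPSS}, each of these is $L(s,\pi\otimes\eta)$ times a
polynomial in the $p^{\pm s}$ with $p\mid M$. After renaming the twists,
\[
F(s)=\sum_\pi P_\pi(s)L(s,\pi),\qquad P_\pi(s)=\sum_rc_{\pi,r}r^{-s}.
\]
Here the $\pi$ are distinct, unramified outside $M$, and have central
characters of finite order. The index $r$ runs over finitely many positive
units of $\Z[1/M]$.

Let $\lambda_\pi(n)$ be the coefficients of $L(s,\pi)$. By strong multiplicity
one \cite{JS} and \cite{KMP}, the functions $\lambda_\pi$ are linearly
independent on the integers prime to $M$. Since $F$ is supported on integers,
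so is each $P_\pi(s)\prod_{p\mid M}L(s,\pi_p)$. Hence so is each $P_\pi$.

It remains to compare functional equations. Fix a parity, and write $\gamma$
for the corresponding $\gamma_\pm$. Let $L_\infty$ be $L(s,\pi_\infty)$ or
$L(s,\pi_\infty\otimes\sgn)$ accordingly, and put
$\gamma_\pi(s)=N_\pi^{s/2}L_\infty(s)$. Let $q\equiv1\pmod{N\prod N_\pi}$ be a
large prime, and let $\chi$ be a primitive character modulo $q$ of this
parity. Then $L(s,\pi\times\chi)$ satisfies \eqref{funceq} with $\gamma_\pi$,
$N_\pi$ and a constant $\epsilon_\pi$. So, for $\Re s<0$,
\[
\sum_\pi\sum_r\Bigl(
\epsilon_\pi\frac{\overline\gamma_\pi(1-s)}{\gamma_\pi(s)}
\frac{c_{\pi,r}\,\chi(N_\pi r)}{r^s}
-\epsilon\frac{\overline\gamma(1-s)}{\gamma(s)}
\frac{\overline{c_{\pi,r}}\,\chi(N/r)}{r^{1-s}}
\Bigr)L(1-s,\widetilde\pi\times\overline\chi)=0.
\]

For fixed $s$, this is an absolutely convergent sum
$\sum_{x\in\Q_{>0}}c(x)\chi(x)$, with $c(x)$ independent of $\chi$. Averaging
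against $\overline\chi(x_0)$ and letting $q\to\infty$ shows that $c(x_0)=0$
for every $x_0$. By linear independence, the inner sum then vanishes formally
for each $\pi$. Explicitly,
\begin{equation}\label{symmetry}
\epsilon_\pi\frac{\overline\gamma_\pi(1-s)}{\gamma_\pi(s)}\,c_{\pi,r}\,r^{-s}
=\epsilon\frac{\overline\gamma(1-s)}{\gamma(s)}\,
\overline{c_{\pi,r'}}\,r'^{\,s-1},
\qquad rr'=N/N_\pi.
\end{equation}

If $c_{\pi,r}\ne0$, then $c_{\pi,r'}\ne0$. So $r'$ is an integer, and
$rN_\pi$ divides $N$. Moreover, $\rho(s)=\gamma(s)/(N^{s/2}L_\infty(s))$ is a
constant multiple of $\overline\rho(1-s)$. It has no zeros or poles in
$\Re s\ge\frac12$, by our hypothesis on $\gamma$ and by \cite{JS}. Thus it has
none at all, and Hadamard's theorem gives $\rho(s)=e^{c_1+c_2s}$. The symmetry
shows that $c_2$ is purely imaginary, while Stirling's formula on the positive
real axis shows that it is real. So $\rho$ is constant, and
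Theorem~\ref{mainthm} is proved.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
We adapt the idea of Booker and Thorne \cite{BT}. In the series $F$,
substitute numbers $w_p$ for $p^{1/2-s}$, where $|w_p|<1$ and almost all $w_p$
are zero. The series for $\log F$ converges absolutely at such a point, so
$F(w)\ne0$.

Fix small $w_p$, for $p\mid N$, at which no nonzero $P_\pi$ vanishes. For
$p\le x$ with $p\nmid N$, and complex numbers $z_\pi$ in a bounded set, put
\[
w_p=\frac1{\sqrt p\,\log\log x}\sum_\pi z_\pi\overline{\lambda_\pi(p)}.
\]
Selberg's orthogonality relation
\[
\sum_{p\le x}\frac{\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}}p
=\delta_{\pi,\pi'}\log\log x+O(1)
\]
holds for $\GL_3$ \cite{AS}. Over these primes it gives $\sum_p|w_p|^2\to0$
and $\sum_p\lambda_\pi(p)p^{-1/2}w_p\to z_\pi$. Hence $F(w)$ tends, locally
uniformly in $z$, to $\sum_\pi d_\pi e^{z_\pi}$, with every $d_\pi\ne0$. By
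Hurwitz's theorem this limit has no zeros. So only one $\pi$ occurs.

Now keep only the primes dividing $N$. The decay of $f(n)$ shows that the
series for $\log P_\pi=\log F-\log L(s,\pi)$ converges absolutely for
$|w_p|\le1$. Thus $P_\pi(s)\ne0$ for $\Re s\ge\frac12$. By \eqref{symmetry},
$P_\pi(s)$ is a constant multiple of $(N/N_\pi)^{-s}\overline{P_\pi}(1-s)$, so
it has no zeros at all. Since $a_1=1$, we conclude that $P_\pi=1$ and
$N_\pi=N$.
\end{proof}

\end{document}
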